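# A Lefschetz theorem for moduli spaces of arbitrary rank Higgs bundles over a Riemann surface

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $\mathcal M(n,d)$ be the moduli space of stable bundles of coprime rank $n$ and degree $d$, with fixed determinant, over a compact Riemann surface $\Sigma$ of genus at least 2. Its Picard group is generated by the theta bundle $\Theta$ [DN]. Jeffrey and Kirwan [JK] computed its intersection pairings, and Earl and Kirwan [EK] used these to find the top degree of its Pontryagin ring, exhibiting a class of that degree which pairs non-trivially with a power of $c_1(\Theta)=nf_2$. Such formulas give the degree of any projective embedding, but they do not say which powers of $\Theta$ give embeddings.

For a Jacobian the answer is Lefschetz's theorem: the square of the theta bundle is globally generated and its cube is very ample, in every genus. Hitchin's moduli space of Higgs bundles [H, N] places the two situations in one family. The general fibre of the Hitchin map is an abelian variety, while $\mathcal M(n,d)$ lies in the most degenerate fibre, the nilpotent cone. Faltings [F] showed that sufficiently large powers of $\Theta$ are globally generated on the whole family. The purpose of this paper is to show that a fixed power suffices.

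From now on $\Sigma$ is any smooth complex projective curve, with genus $g\ge0$ and canonical bundle $\omega$. All fields contain $\mathbf C$.

Fix a vector bundle $N$ over $\Sigma$. An *$N$-Higgs bundle* is a vector bundle $E$ with a homomorphism $N\otimes E\to E$. No integrability is required, and stability is tested on invariant subsheaves. Let $\mathcal H(n,d)$ be the moduli scheme of semistable $N$-Higgs bundles of rank $n$ and degree $d$ [Si, Thm. 4.7]. Put $c=\gcd(n,d)$ and choose a bundle $G$ of rank $n/c$ with $\chi(G,E)=0$. Let $\Theta$ be the line bundle on $\mathcal H(n,d)$ with fibres $\det R\mathrm{Hom}(G,E)^{-1}$.

**THEOREM 1.** *Suppose that $n$ and $d$ are coprime. Then $\Theta^m$ is globally generated on $\mathcal H(n,d)$ for $m\ge21$. If $m\ge21q+22$, then*
$$H^0(\mathcal H(n,d),\Theta^m)\to H^0(T,\Theta^m)$$
*is surjective for every subscheme $T$ of length $q$. In particular, for $m\ge64$ the global sections of $\Theta^m$ embed every projective subscheme of $\mathcal H(n,d)$.*

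The bounds are independent of $n$, $d$, $\Sigma$ and $N$. When $N=\omega^{-1}$, the theorem says that $\Theta^{64}$ is very ample relative to the Hitchin map, over reducible and non-reduced spectral curves as well as smooth ones. The same holds for compactified Jacobians of arbitrary curves.

**THEOREM 2.** *Let $C\subset\mathbf P^r$ be any one-dimensional closed subscheme, and let $n$ and $\chi$ be coprime. On the moduli scheme of stable sheaves over $C$ with Hilbert polynomial $nt+\chi$, put*
$$\Theta=\det R\Gamma(E(1))^{\chi}\otimes\det R\Gamma(E)^{-\chi-n}.$$
*Then $\Theta^m$ is globally generated for $m\ge21$ and very ample for $m\ge64$.*

Without coprimality no absolute bound exists, even for $N=0$ [P, §6]. The common factor is, however, the only obstruction.

**THEOREM 3.** *For arbitrary $n$ and $d$, the bundle $\Theta^m$ is globally generated on $\mathcal H(n,d)$ whenever $m>21c(c+1)$.*

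For $N=0$, bounds quadratic in $n$ were found by Le Potier [LP] and by Popa and Roth [PR] for global generation, and by Esteves and Popa [EP] for very ampleness on the stable locus. The recent preprint [LB] gives a linear bound for global generation. Esteves [E] treated rank one sheaves over integral curves. Álvarez-Cónsul and King [AK] constructed theta functions for sheaves over arbitrary projective schemes.

The proof studies the generic homomorphism from a test object to $E$, as in [Sc] and [PR]. If this homomorphism is non-zero, its image moves in a large family, and so a certain space of homomorphisms is large. In §4 we bound such spaces by a process following the continued fraction of the slope. This uses the division algebra argument of Ivanyos, Qiao and Subrahmanyam [IQS], versions of which also underlie [DM] and [LB]. The error terms are multiplicities of stable factors, and in §§5 and 6 we bound these by computing degrees along a line of test objects.

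## 2. Test modules

Let $\mathcal A$ be a sheaf of $\mathcal O_\Sigma$-algebras, not necessarily commutative, which is locally free of finite rank. A *module* over a field $K$ is a coherent sheaf on $\Sigma_K$ with a left action of $\mathcal A$. Rank and degree are those of the sheaf. Stability, Hom and Ext refer to modules, and hom and ext denote dimensions.

Every module has a Harder–Narasimhan filtration, in which torsion has slope $+\infty$. It is functorial and commutes with field extension. We write $E_{>\sigma}$ and $E_{\ge\sigma}$ for its terms, $E_{\le\sigma}$ and $E_{<\sigma}$ for the corresponding quotients, and $E_\sigma$ for its graded pieces. The *slopes* of $E$ are the $\sigma$ with $E_\sigma\ne0$. The *factors* of a torsion-free module $E$ are the stable Jordan–Hölder factors $R$ of the $E_\sigma$ over $\bar K$, and $[E:R]$ denotes the multiplicity. Put
$$\delta_\tau(E)=\tau\operatorname{rk}E-\deg E.$$

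Fix a point $x\in\Sigma$. A *test module* of *level* $k$ is an extension
$$0\to\mathcal A(-ax)^k\to F\to\mathcal A|_y\to0,\tag{1}$$
where $y=y_1+\dots+y_M$ is a reduced divisor. The extension class consists of vectors $u_i\in(\mathcal A|_{y_i})^k$. The *determinant* of $F$ is $\mathcal O(y-kax)$, and its *threshold* $\tau$ is defined by $M=k(\tau+a+1-g)$.

The outer terms of (1) are induced from $\mathcal O_\Sigma$. Hence $R\mathrm{Hom}(F,E)$ is the shifted cone of
$$R\Gamma(E(ax))^k\to E|_y,\qquad\phi\mapsto(u_i\cdot\phi(y_i))_i,\tag{2}$$
where the restriction to $y$ is derived. It follows that $\mathrm{Ext}^2(F,-)=0$ and
$$\chi(F,E)=-k\,\delta_\tau(E).$$
For general $u_i$ the module $F$ is locally free over $\mathcal A$, and then $\mathrm{Ext}^1(F,-)$ vanishes on torsion modules.

**THEOREM 4.** *Let $\mu$ be a rational number whose denominator in lowest terms is at least $n$. Let $k\ge21n$ with $k\mu\in\mathbf Z$, let $\xi$ be a line bundle of degree $k(\mu+1-g)$, and let $a$ be sufficiently large. Given a module $E$ over $\mathbf C$ of rank at most $n$, let $F$ be a general test module of level $k$ and determinant $\xi$, so of threshold $\mu$. Then*

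* *$\mathrm{Hom}(F,E)=0$ if all slopes of $E$ are at most $\mu$;*
* *$\mathrm{Ext}^1(F,E)=0$ if all slopes of $E$ are at least $\mu$.*

This will be proved in §6.

## 3. The Theta Bundle: Proofs of Theorems 1, 2 and 3

An $N$-Higgs bundle $E$ is a module over the tensor algebra $\Lambda$ of $N$. The image $\mathcal A$ of $\Lambda$ in $\mathcal End\,E$ is locally free of finite rank. Lifting the $u_i$ turns a test module over $\mathcal A$ into one over $\Lambda$, without changing (2) on $\mathcal A$-modules. So Theorem 4 applies over $\Lambda$.

Let $F$ be an iterated extension of test modules over $\Lambda$, whose levels add up to $mn/c$ and whose determinants multiply to $(\det G)^m$. A class in $K_0(\Sigma)$ is determined by its rank and determinant. Thus, in any family of $N$-Higgs bundles of rank $n$ and degree $d$, the perfect complex $R\mathrm{Hom}(F,E)$ has rank zero and determinant $\Theta^{-m}$. It defines a section $\vartheta_F$ of $\Theta^m$, which is non-zero at $E$ exactly when $\mathrm{Hom}(F,E)=0$.

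**Proof of Theorem 1:** Global generation is Theorem 4 with $\mu=d/n$ and $k=mn$.

Let $T$ have length $q$, and let $\mathbb E$ be the direct image on $\Sigma$ of the universal family over $\Sigma\times T$. It is semistable of rank $qn$ and slope $\mu$. We claim that its only stable quotients of slope $\mu$ are its restrictions $E_t$ to the points of $T$. To see this we may take $T$ local, with maximal ideal $\mathfrak m$. Suppose $f:\mathbb E\to E_t$ does not kill $\mathfrak m\mathbb E$. After composing with an element of $\mathcal O_T$ we may assume that it does kill $\mathfrak m^2\mathbb E$. Then $f$ splits the self-extension of $E_t$ given by a non-zero tangent vector to $T$, which is impossible.

Choose $k_+$ with $21n\le k_+<22n$ and $k_+d\equiv1\pmod n$. Put $k_-=mn-k_+>21qn$. The numbers
$$\mu_\pm=\mu\mp\frac1{nk_\pm}$$
have denominators $k_\pm$. We shall choose test modules $F_\pm$ with levels $k_\pm$, thresholds $\mu_\pm$ and determinants multiplying to $(\det G)^m$. Note that $\chi(F_\pm,E_t)=\pm1$.

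Choose $F_+$ with $\mathrm{Ext}^1(F_+,E_t)=0$ for all $t$. Then $\mathrm{Hom}(F_+,\mathbb E)$ is free of rank one over $\mathcal O_T$, and a generator $\phi$ is non-zero in every $E_t$. By the claim, all slopes of $\operatorname{coker}\phi$ exceed $\mu$. They are therefore at least $\mu+1/(qn^2)\ge\mu_-$. So we may choose $F_-$ with
$$\mathrm{Ext}^1(F_-,\operatorname{coker}\phi)=0,\qquad\mathrm{Hom}(F_-,E_t)=0\ \text{ for all }t.$$
Then $\mathrm{Ext}^1(F_-,\mathbb E)$ is free of rank one over $\mathcal O_T$, and
$$\phi_*:\mathrm{Ext}^1(F_-,F_+)\to\mathrm{Ext}^1(F_-,\mathbb E)$$
is surjective. If $F$ is the extension with class $\zeta$, then $\vartheta_F|_T$ is the connecting map $\phi\mapsto\phi_*\zeta$, under an identification of determinant lines which is independent of $\zeta$. Hence these sections span $H^0(T,\Theta^m)$. □

**Proof of Theorem 2:** A general linear subspace of codimension two misses $C$, and its complement is the total space of $\mathcal O(1)^{r-1}$ over $\mathbf P^1$. Direct image identifies pure one-dimensional sheaves over $C$ with the $\mathcal O(-1)^{r-1}$-Higgs bundles over $\mathbf P^1$ which are killed by a fixed ideal of $\Lambda$. It preserves stability and $\Theta$. So the moduli scheme is a projective subscheme of $\mathcal H(n,\chi-n)$, and Theorem 1 applies. □

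**Proof of Theorem 3:** Write $(n,d)=c(n_0,d_0)$. Choose $k_+$ with $21n\le k_+<21n+n_0$ and $k_+d_0\equiv1\pmod{n_0}$. Put $k_-=mn_0-k_+>21cn$ and $\mu_\pm=\mu\mp1/(n_0k_\pm)$.

Given a semistable $E$, choose $F_+$ with $\mathrm{Ext}^1(F_+,R)=0$ for every factor $R$ of $E$. Put $H_R=\mathrm{Hom}(F_+,R)$. The cokernel of $F_+\to R\otimes H_R^*$ has rank at most $cn$ and has no non-zero map to $R$. Its slopes therefore exceed $\mu$, and so are at least $\mu_-$. Choosing $F_-$ as above, we obtain surjections
$$\mathrm{Ext}^1(F_-,F_+)\to\mathrm{Hom}(H_R,\mathrm{Ext}^1(F_-,R))$$
onto spaces of square matrices. A suitable extension $F$ makes all these matrices invertible, and then $\vartheta_F(E)\ne0$. □

## 4. Bounds for spaces of homomorphisms

In §§4 and 5 we fix a rational number $\nu$ and write $\delta=\delta_\nu$. Call a module *low* if all its slopes are at most $\nu$, and *high* if they all exceed $\nu$. Submodules of low modules are low, and quotients of high modules are high. There are no non-zero maps from high to low modules. We have $\delta\ge0$ on low modules and $\delta\le0$ on high ones.

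Fix a low module $Z$ of rank $z$, and define the *excess*
$$\operatorname{ex}(W)=\hom(W,Z)-z\,\delta(W).$$
For $U\subset W$ we have $\operatorname{ex}(W)\le\operatorname{ex}(U)+\operatorname{ex}(W/U)$.

Define fractions $\nu_l=d_l/r_l$ in lowest terms by $\nu_0=\nu$ and
$$r_{l+1}d_l-r_ld_{l+1}=1,\qquad1\le r_{l+1}\le r_l.$$
Put $\epsilon_l=\nu r_l-d_l$. The vector $(r_{l-1},d_{l-1})+(r_{l+1},d_{l+1})$ is an integer multiple of $(r_l,d_l)$, with multiplier at least 2. So the sequence $\epsilon_l$ is convex. Also $\epsilon_0=0$ and $r_l\epsilon_{l+1}=r_{l+1}\epsilon_l+1$. Hence
$$\nu_l-\nu_{l+1}\ge\frac1{r_l^2},\qquad\epsilon_l<\epsilon_{l+1}\le\epsilon_l+\frac1{r_l}.\tag{3}$$
An integer vector $(r',d')$ with $r'>0$ and $d'/r'\le\nu$ is a non-negative integer combination of two consecutive $(r_i,d_i)$. Therefore
$$\nu r'-d'\ge\epsilon_l\ \text{ if }d'/r'\le\nu_l,\qquad\nu r'-d'\ge\epsilon_{l+1}\ \text{ if }d'/r'<\nu_l.\tag{4}$$

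In the next three lemmas $l$ is fixed, and $Z$ is defined over a field $\kappa$ or over the rational function field $\kappa(s)$.

**LEMMA 5.** *Suppose given finitely many torsion-free modules $A$ over $\kappa$, with all slopes greater than $\tau=\nu_{l+1}$. There are a regular extension $\kappa'$ of $\kappa$, a central division algebra $D$ over $\kappa'$ of dimension $t^2$ which remains a division algebra over $\kappa'(s)$, and a module $\mathcal G$ over $\kappa'$ with a right action of $D$, such that:*

*(a) $\hom(\mathcal G,Z)\le t^2z\,\epsilon_{l+1}$;*

*(b) for each $A$, the left $D$-vector space $\mathrm{Hom}_D(\mathcal G,A\otimes D)$ has dimension $-r_{l+1}\delta_\tau(A)$, and the images of its elements generate a submodule of full rank.*

**Proof:** Write $r=r_{l+1}$, and let $E$ be $Z$ or one of the $A$. Fix a large $a$. Consider test modules $F$ of threshold $\tau$ and level $k=rt$, with a given reduced divisor $y$. Below, $O(1)$ means bounded independently of $t$ and $y$.

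We count the pairs $(u,\phi)$ for which $\phi\ne0$ lies in the kernel of (2). The components of $\phi$ span a subspace of $H^0(E(ax))$, which depends on $O(1)$ parameters. This subspace generates a submodule $I_0\subset E$, whose saturation $I$ has rank $i$, say. The length of $I/I_0$ is $O(1)$, so the vanishing of (2) imposes at least $Mi-O(1)$ linear conditions on $u$. For general $u$, the $\phi$ with given numerical invariants therefore form a set of dimension at most
$$k\big(h^0(I(ax))-i(\tau+a+1-g)\big)+O(1).$$
If $H^1(I(ax))=0$, this is $-k\delta_\tau(I)+O(1)$. Otherwise $I(ax)$ has a non-zero map of sheaves to $\omega$, so $h^0(I(ax))\le g+(i-1)(a+c_E)$ for a constant $c_E$. The bound is then negative for large $a$ and $t$. Thus
$$\hom(F,E)\le t\max_{I\subset E}\big(-r\delta_\tau(I)\big)+O(1).\tag{5}$$
The maximum is an integer. For $E=Z$ it is at most $z\epsilon_{l+1}$. For $E=A$ it is attained only at $I=A$. Since $\hom(F,A)\ge\chi(F,A)$, the count also shows that some map $F\to A$ is generically surjective when $t$ is large.

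Let $\kappa_1$ be the function field of $\Sigma^M$ over $\kappa$, and let $\sigma$ permute the factors in cycles of length $t$. Let $D$ be the skew field of fractions of the twisted polynomial ring $\kappa_1[w;\sigma]$. It has centre $\kappa'=\kappa_1^\sigma(w^t)$ and maximal subfield $\kappa_1(w^t)$. The same construction over $\kappa(s)$ gives $D\otimes\kappa'(s)$.

The $M$ tautological points form $M/t$ closed points of $\Sigma_{\kappa'}$, each with residue field $\kappa_1(w^t)$. Placing a copy of $D$ at each of them gives a torsion sheaf $\mathcal D$ with a right action of $D$. Let $\mathcal G$ be a general $D$-linear extension of $\mathcal A\otimes\mathcal D$ by $\mathcal A(-ax)^r\otimes D$.

After splitting $D$, Morita equivalence identifies $\mathcal G$ with $F^t$ for a test module $F$ as above. This $F$ may be taken general, because the rational points of a vector space are Zariski dense. Since $\mathrm{Hom}(\mathcal G,E)\cong\mathrm{Hom}_D(\mathcal G,E\otimes D)$ is a vector space over a division algebra of dimension $t^2$, the number $\hom(F,E)$ is divisible by $t$. For large $t$ the error in (5) can therefore be dropped, and the lemma follows. □

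**LEMMA 6.** *Let $W$ be a low module with an action of $D$, over $\kappa'$ or $\kappa'(s)$. Let $\phi:\mathcal G\to W$ be $D$-linear, and let $U$ be the kernel of $W\to(\operatorname{coker}\phi)_{\le\nu}$.*

*(a) If $\phi$ is non-zero in $W_{<\nu_l}$, then $\operatorname{ex}(U)\le0$.*

*(b) If $\phi$ is non-zero in $W_{\le\nu_l}$, then $\operatorname{ex}(U)\le t^2z/r_l$.*

**Proof:** Since $U/\operatorname{im}\phi$ is high, $\hom(U,Z)\le\hom(\mathcal G,Z)\le t^2z\epsilon_{l+1}$.

If $B$ is a sheaf with an action of $D$, then $\chi(B)$ and $\chi(B(x))$ are divisible by $t^2$, and so are the rank and degree of $B$. In case (a), apply this to the non-zero module $U_{<\nu_l}$. By (4),
$$\delta(U)\ge\delta(U_{<\nu_l})\ge t^2\epsilon_{l+1}.$$
In case (b) we find similarly that $\delta(U)\ge t^2\epsilon_l$, and we use (3). □

**LEMMA 7.** *Let $A$ be as in Lemma 5, and let $A\to W$ be a map to a low module over $\kappa$ or $\kappa(s)$. After a regular extension of $\kappa$, there are an integer $j\ge1$, a map of modules $H\to A^j$ over $\kappa$, and a submodule $U\subset W^j$ containing the image of $H$, such that:*

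* *$U/\operatorname{im}H$ is high, $W^j/U$ is low, and $\operatorname{ex}(U)\le0$;*
* *the map $A^j\to(W^j/U)_{<\nu_l}$ is zero.*

**Proof:** Take $j=t^2$ and start from $W'=W\otimes D$. If $A\otimes D\to W'_{<\nu_l}$ is non-zero, then by Lemma 5(b) so is its composite with some $D$-linear map $\mathcal G\to A\otimes D$. Divide $W'$ by the submodule given by Lemma 6(a), and repeat. The rank drops each time, so the process stops. Let $H$ be the sum of the copies of $\mathcal G$ used. □

A *reduction of $W$ of size $j$* is a low quotient of $W^j$ over some extension field.

**PROPOSITION 8.** *Let $W$ be low, and let $\mathcal S$ be a set of stable modules. Suppose that numbers $\beta_l\ge0$ satisfy*
$$[B:R]\le j\beta_l\operatorname{rk}R$$
*for every reduction $B$ of $W$ of size $j$ and every factor $R\notin\mathcal S$ of $B$ of slope $\nu_l$. Then $W$ has a reduction $B$, of some size $j$, with all its factors in $\mathcal S$ and*
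$$j\operatorname{ex}(W)\le\operatorname{ex}(B)+jz\sum_l\beta_l.$$

**Proof:** We use descending induction on $l$, starting from $B=W$ and $l$ large. Suppose that $B$ has size $j$ and that all factors of $B_{\le\nu_{l+1}}$ lie in $\mathcal S$. It suffices to obtain the same property for $\nu_l$ while lowering $\operatorname{ex}(B)/j$ by at most $z\beta_l$.

First apply Lemma 7 to the identity map of $B_{>\nu_{l+1}}$, and divide the corresponding power of $B$ by the resulting $U$. This does not lower $\operatorname{ex}(B)/j$. So we may assume that $B$ has no slope strictly between $\nu_{l+1}$ and $\nu_l$, and that the field is algebraically closed.

Let $A$ be the smallest submodule of $B_{\ge\nu_l}$ for which $B_{\ge\nu_l}/A$ is zero or semistable of slope $\nu_l$, with all its factors in $\mathcal S$. Let $\bigoplus R^{m_R}$ be the largest polystable quotient of $A$ of slope $\nu_l$. None of these $R$ lies in $\mathcal S$, so $m_R\le j\beta_l\operatorname{rk}R$. Choose $i\ge1$ so that
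$$v=i\max_R\frac{m_Rr_l}{\operatorname{rk}R}$$
is an integer. Then $v\le ijr_l\beta_l$.

Apply Lemma 5 to $A$, to each $R$, and to the kernel of $A\to\bigoplus R^{m_R}$. Each $\mathrm{Hom}_D(\mathcal G,R\otimes D)$ has $D$-dimension $\operatorname{rk}R/r_l$. Hence there is a $D$-linear map
$$\mathcal G^v\to\bigoplus(R\otimes D)^{im_R}$$
whose $im_R$ components are linearly independent over $D$ for each $R$. Its cokernel has no non-zero map to any $R$. By the dimension formula in Lemma 5(b), it lifts to $A'=A^i\otimes D$.

Consider the $v$ lifted maps in turn. Whenever one is non-zero in the current $A'_{\le\nu_l}$, divide $A'$ by the submodule given by Lemma 6(b). At the end all $v$ maps vanish in $A'_{\le\nu_l}$, which is therefore zero. The submodule removed has excess at most $vt^2z/r_l\le ijt^2z\beta_l$. Dividing $B^i\otimes D$ by it gives the required reduction, of size $ijt^2$. □

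## 5. Families over a curve

Let $S$ be a smooth projective curve over $\kappa$, and let $p:\Sigma\times S\to\Sigma_\kappa$ be the projection. A *family* is a coherent $\mathcal A$-module $\mathcal W$ on $\Sigma\times S$. Its generic fibre $W$ is a module over $\kappa(S)$.

**LEMMA 9.** *If $\mathcal W$ is torsion-free and the slopes of $W$ are at most $\sigma$, then so are the slopes of $p_*\mathcal W$. For any family, if the slopes of $W$ are at least $\sigma$, then so are those of $R^1p_*\mathcal W$.*

**Proof:** Work over $\bar\kappa$, and let $J$ be a sum of many general points of $S$. In the first case $p_*\mathcal W(-J)=0$, so $p_*\mathcal W$ embeds in the sum of the fibres over $J$. In the second case $R^1p_*\mathcal W(J)=0$, so $R^1p_*\mathcal W$ is a quotient of that sum. □

Suppose that $\mathcal W$ is torsion-free and $W$ is semistable of slope $\sigma$, with denominator $r$. Then
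$$\lambda(\mathcal W)=\delta_\sigma(Rp_*\mathcal W)$$
is non-negative by Lemma 9. It is unchanged on twisting by a line bundle from $S$.

Let $\mathcal R$ be the quasi-projective moduli scheme of semistable modules with the rank and degree of $W$ [Si, Thm. 4.7]. Define $\Theta$ on $\mathcal R$ as in §1, using a bundle of rank $r$. It descends to $\mathcal R$ by Kempf's lemma [DN], since automorphisms of polystable modules act trivially on its fibres.

**LEMMA 10.** *The scheme $\mathcal R$ is projective, and $\Theta$ has positive degree on every curve in it. The $\Theta$-degree $\operatorname{ht}(W)$ of the map $S\to\mathcal R$ defined by $W$ is at most $r\lambda(\mathcal W)$.*

**Proof:** We follow Langton [La], working over $\bar\kappa$. If some fibre of $\mathcal W$ has a quotient $B$ with $\delta_\sigma(B)>0$, replace $\mathcal W$ by the kernel of $\mathcal W\to B$. This lowers the non-negative integer $r\lambda$. So eventually all fibres are semistable, and then $r\lambda=\deg\Theta$ by Riemann–Roch.

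Any map from an open curve to $\mathcal R$ comes, after a finite cover, from a module over the function field. This module extends to a torsion-free family because $\mathcal A$ is coherent. Hence $\mathcal R$ is proper.

Finally, suppose that all fibres are semistable and $\lambda=0$. For large $J$, the module $p_*\mathcal W(J)$ is then semistable of slope $\sigma$ and surjects onto every fibre. The fibres have only finitely many factors between them, so the map to $\mathcal R$ is constant. □

Note that $\operatorname{ht}$ is additive under direct sums.

Now take $S=\mathbf P^1$, with coordinate $s$. By the *generic line* we mean the fibre of $p$ over the generic point of $\Sigma_\kappa$. Put
$$\Phi(\mathcal W)=\delta(Rp_*\mathcal W(-1)),\qquad\text{so that}\qquad\Phi(\mathcal W(e))=\Phi(\mathcal W)+e\,\delta(W).$$

**PROPOSITION 11.** *Let $\mathcal Y$ be a torsion-free family with $Y$ low, and let $v\ge1$. Suppose that $\mathcal Y(1-v)$ is globally generated on the generic line, and put $\Psi=\Phi(\mathcal Y(1))$. After a regular extension of $\kappa$, there is a submodule $U\subset Y^j$, for some $j$, such that $\operatorname{ex}(U)\le0$, the quotient $W=Y^j/U$ is low, and*
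$$\sum_l\frac{\operatorname{rk}W_{<\nu_l}}{r_l^2}\le\frac{j\Psi}v,\qquad\sum_l\frac{\operatorname{ht}(W_{\nu_l})}{r_l}\le j\Psi.$$

**Proof:** The module $A=p_*\mathcal Y$ is low. Since $R^1p_*\mathcal Y$ is torsion, $\delta(A)\le\Psi$.

For each of the finitely many $l$ with $Y_{<\nu_l}\ne0$, apply Lemma 7 to the map from the appropriate power of $A_{>\nu_{l+1}}$ to the quotient obtained so far. This gives $U$ with $\operatorname{ex}(U)\le0$, and a map $H\to A^j$ over the extended field $\kappa$ with $U/\operatorname{im}H$ high. Moreover $A^j_{>\nu_{l+1}}\to W_{<\nu_l}$ vanishes for every $l$.

On the generic line, choose sections of $\mathcal Y^j(1-v)$ giving a generic basis of $W_{<\nu_l}$. Multiply them by $1,s,\dots,s^{v-1}$. The resulting generic sections of $A^j$ have images in $W_{<\nu_l}$ which are independent over $\kappa(\Sigma)$. Hence
$$v\operatorname{rk}W_{<\nu_l}\le j\operatorname{rk}A_{\le\nu_{l+1}}.$$
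The first inequality now follows from (3), because
$$\sum_l(\nu_l-\nu_{l+1})\operatorname{rk}A_{\le\nu_{l+1}}\le\int_{-\infty}^\nu\operatorname{rk}A_{\le\sigma}\,d\sigma=\delta(A).$$

Let $\mathcal U\subset\mathcal Y^j$ be the saturated family extending $U$, with quotient $\mathcal W$. Let $\mathcal N\subset\mathcal U$ be the image of $p^*H$. Then $R^1p_*\mathcal N(-1)=0$, so $R^1p_*\mathcal U(-1)=R^1p_*(\mathcal U/\mathcal N)(-1)$ is high by Lemma 9. Also $p_*\mathcal U(-1)$ is low. Thus $\Phi(\mathcal U)\ge0$, and
$$\Phi(\mathcal W)\le j\Phi(\mathcal Y)\le j\Psi.$$

Extend the Harder–Narasimhan filtration of $W$ by saturated subfamilies. By additivity,
$$\Phi(\mathcal W)=\sum_\sigma\lambda(\mathcal W_\sigma)+\int_{-\infty}^\nu\operatorname{rk}Rp_*\mathcal W_{\le\sigma}(-1)\,d\sigma.$$
The integrand is the degree of $\mathcal W_{\le\sigma}$ on the generic line. It is non-negative, because $\mathcal W_{\le\sigma}$ is globally generated there. Lemma 10 now gives the second inequality. □

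## 6. The Generic Test Module: Proof of Theorem 4

Take $a$ large, so that in particular $M>\max(n^2,4)$. Let $y$ be the generic member of $|\xi(kax)|$. Its Galois group is the symmetric group $S_M$ [ACGH, Ch. III §1]. Let $K$ be a maximal algebraic extension of the function field of $|\xi(kax)|$ over which this Galois group is the alternating group $A_M$. Proper subgroups of $A_M$ have index at least $M$. Therefore:

* $y$ is a single closed point of degree $M$ over $K$, and over every regular extension of $K$;
* every proper finite extension of $K$ has degree at least $M$.

In particular, a stable module over $K$ of rank at most $n$ has only scalar endomorphisms, and so remains stable over $\bar K$. Also, a stable module over $\bar K$ of rank at most $n$ whose moduli point is $K$-rational is defined over $K$. Indeed the obstruction is a Brauer class whose index divides the rank.

Let $V=\mathrm{Ext}^1(\mathcal A|_y,\mathcal A(-ax)^k)$, a vector space over $K$. For $u\in V$ let $F_u$ be the test module (1). The connected group
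$$\Gamma=GL_k\times\mathrm{Res}_{K(y)/K}\mathbf G_m$$
acts on $V$ through automorphisms of the outer terms of (1).

For general $u$, the dual $F_u^\vee=\mathcal Hom_{\mathcal A}(F_u,\mathcal A)$ is a locally free module over the opposite algebra. It satisfies $\chi(F_u^\vee,-)=-k\delta_{2g-2-\mu}$, so we call $2g-2-\mu$ its threshold. Serre duality gives
$$\mathrm{Ext}^1(F_u,E)^*=\mathrm{Hom}(F_u^\vee,\mathcal Hom_{\mathcal O}(E,\omega)).\tag{6}$$
Hence Theorem 4 follows from the next proposition.

**PROPOSITION 12.** *Let $F$ be the generic member of either family, $F_u$ or $F_u^\vee$. Let $E$ be a module over $K$, for the corresponding algebra, of rank at most $n$. If no slope of $E$ exceeds the threshold of $F$, then $\mathrm{Hom}(F,E)=0$.*

We first record two properties which the families share.

**LEMMA 13.** *For sufficiently large $a$, both families have the following properties.*

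*(a) The general member $F$ contains a fixed module $F'$, with torsion quotient. For torsion-free $E$ over $K$, the spaces $\mathrm{Hom}(F,E)$ along a general line in $\mathbf P(V)$ extend to a subbundle $\mathcal K\subset\mathrm{Hom}(F',E)\otimes\mathcal O$ of degree at least $-M\operatorname{rk}E$.*

*(b) Let $F$ be the generic member, considered over a regular extension $L$ of $K$. Let $I$ be a torsion-free quotient of $F$ of rank at most $n$. Then the map $V_L\to\mathrm{Ext}^1(F,I)$ induced by the Kodaira–Spencer map is surjective.*

**Proof:** (a) For $F_u$, take $F'=\mathcal A(-ax)^k$. Then $\mathcal K$ is the kernel of a map to $E|_y\otimes\mathcal O(1)$. For $F_u^\vee$, take $F'=\mathcal A(ax-y)^k$. Then $\mathcal K$ is the kernel of a map to the cokernel of
$$u:E|_y\otimes\mathcal O(-1)\to(E|_y)^k\otimes\mathcal O.$$
In both cases the target is globally generated of degree $M\operatorname{rk}E$, so its subsheaves have at most this degree.

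(b) Suppose not. By Serre duality there is then a non-zero pairing $F_u^\vee\otimes_{\mathcal A}F_u\to\omega$, of rank at most $n$, which annihilates the image of $V_L$. This condition is the same for both families. Let $J$ be the image of the corresponding map $F_u\to\mathcal Hom_{\mathcal O}(F_u^\vee,\omega)$. The pairing comes from a non-zero functional on $\mathrm{Ext}^1(F_u,J)$. So it suffices to show that both maps
$$V_L\to\mathrm{Ext}^1(\mathcal A|_y,J)\to\mathrm{Ext}^1(F_u,J)$$
are surjective.

Over $\bar K$, specialise the $u_i$ to basis vectors, distributed as evenly as possible. Then $F_u$ becomes $\bigoplus\mathcal A\otimes L_j$, where the $L_j$ are line bundles of degree within 1 of $\mu+1-g$. By semicontinuity, the vector bundles underlying the generic $F_u$ and $F_u^\vee$ have Harder–Narasimhan slopes bounded independently of $a$. The same is then true of $J$. So $H^1(J(ax))=0$ for large $a$, and the second map is surjective.

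The image $J_0$ of $\mathcal A(-ax)^k$ has colength at most $na+O(1)$ in $J$. But $J/J_0$ is supported at the closed point $y$, whose degree is $M=ka+O(1)$. Hence $J_0=J$ for large $a$, and the first map is surjective. □

**Proof of Proposition 12:** We use induction on the rank, for both families at once. Our hypotheses persist when $n$ is lowered, so we may assume that $\operatorname{rk}E=n$. We write $\mu$ for the threshold of $F$.

Let $\mathcal S$ be the set of stable modules of rank less than $n$ which are defined over $K$. By induction and (6), every $R\in\mathcal S$ satisfies
$$\mathrm{Hom}(F,R)=0\ \text{ if its slope is}\le\mu,\qquad\mathrm{Ext}^1(F,R)=0\ \text{ if its slope is}>\mu.\tag{7}$$

Suppose that $\mathrm{Hom}(F,E)\ne0$. Let $P$ be the variety of pairs $(u,\phi:F\to E)$, a vector bundle over an open subset of $V$. Put $L=K(P)$, and let $\phi$ be the generic homomorphism. Let $L_0\subset L$ be the field of invariants of $\Gamma\times\mathbf G_m$, where $\mathbf G_m$ scales $\phi$. The extensions $L/L_0$ and $L_0/K$ are regular. The image $I$ of $\phi$ is defined over $L_0$, as are all submodules of $E$ constructed canonically from $F$ and $I$.

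*Step 1: a large space of homomorphisms.*

A derivation $\partial$ of $L/K$ acts on $E_L$. For every submodule $X\subset E_L$ it induces a homomorphism $X\to E/X$, compatibly with inclusions. In particular it gives $\partial\phi\in\mathrm{Hom}(F,E/I)$. Up to sign, the boundary of $\partial\phi$ in $\mathrm{Ext}^1(F,I)$ is the image of the Kodaira–Spencer class of $\partial$. The derivations along the fibres of $P\to V$ give the image of $\mathrm{Hom}(F,E)$. By Lemma 13(b), it follows that every map $F\to E/I$ has the form $\partial\phi$, and that $\mathrm{Ext}^1(F,I)\to\mathrm{Ext}^1(F,E)$ is zero.

The modules killed by $\mathrm{Ext}^1(F,-)$ are closed under quotients and extensions. Let $\tilde X/I$ be the largest such submodule of $E/I$, and put $\tilde Z=E/\tilde X$. Then $\tilde Z$ is torsion-free, and by (7)
$$\mathrm{Hom}(R,\tilde Z)=0\quad\text{for }R\in\mathcal S\text{ of slope}>\mu.\tag{8}$$
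Every map $F\to\tilde Z$ lifts to $E/I$, and so factors through $\phi:F\to\tilde X$. The map $\mathrm{Ext}^1(F,\tilde X)\to\mathrm{Ext}^1(F,E)$ is zero, so
$$\hom(F,\tilde Z)\ge\operatorname{ext}^1(F,\tilde X)>k\,\delta_\mu(\tilde X)\ge0.\tag{9}$$

Let $\sigma'$ be the largest slope of $\tilde Z$. We shall apply §§4 and 5 with $\nu=\max(\mu,\sigma')$. Put
$$\Delta=\delta(\tilde X)=\delta_\mu(\tilde X)+(\nu-\mu)\operatorname{rk}\tilde X.$$
Let $Z$ be whichever of $\tilde Z$ and $\tilde Z_{\sigma'}$ has the larger ratio $\rho=\hom(F,Z)/z$, where $z=\operatorname{rk}Z$. By (9), $\rho\ge k\delta_\mu(\tilde X)/\operatorname{rk}\tilde Z$. By Riemann–Roch, $\rho\ge k(\nu-\mu)$. Hence $\Delta\le\rho n/k$, and so
$$\hom(F,Z)\ge21z\Delta.\tag{10}$$

We claim that $\Delta\ge1/n$. Let $\sigma$ be the smallest slope of $\tilde X$. By (9) there is a non-zero composite $F\to\tilde X\to\tilde Z$, so $\sigma\le\sigma'$. If $\sigma=\sigma'$, this composite factors through $\tilde X_\sigma$, which is a submodule of $E_\sigma$ of rank less than $n$. All factors of $\tilde X_\sigma$ then lie in $\mathcal S$, contradicting (7). So $\sigma<\sigma'$, and
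$$\Delta\ge(\sigma'-\sigma)\operatorname{rk}\tilde X_\sigma\ge\frac1{\operatorname{rk}\tilde Z_{\sigma'}}\ge\frac1n.$$

Finally, define $X$ by $X/I=(E/I)_{>\nu}$. Then $X\subset\tilde X$, the quotient $E/X$ is low, and $\delta(X)\le\Delta$. Every map $F\to Z$ factors through $\phi:F\to X$. Indeed it extends to a map $X\to\tilde Z$, and the induced map from the high module $X/I$ to the low module $\tilde Z/Z$ vanishes.

*Step 2: restriction to a curve.*

Put $b=Mn$. By Lemma 13(a), $\mathcal K(b)$ is globally generated. Consider the curves $(u_0+su_1,\phi(s))$ in $P$ for which $\phi(s)$ is a section of $\mathcal K(2b)$. Let $\kappa$ be the function field of the variety of such curves. Evaluation at $s$ makes $\kappa(s)$ a purely transcendental extension of $L(s)$.

Let $\mathcal X\subset p^*E$ be the saturated family over $\mathbf P^1_\kappa$ extending $X$. The complex $Rp_*(p^*E/\mathcal X)(-1)$ is a low module in degree zero. Hence $\Phi(\mathcal X)\le0$, and
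$$\Phi(\mathcal X(e))\le e\Delta\qquad(e\ge0).$$
The map $\phi(s):p^*F'(-2b)\to\mathcal X$ has generically high cokernel. So $R^1p_*\mathcal X(e-1)$ is high for $e\ge2b$, and then
$$\delta(p_*\mathcal X(e-1))\le e\Delta.$$

On the generic line, $\mathcal X$ is a sum of fewer than $n$ line bundles. Let $\mathcal Y_e\subset\mathcal X$ be the saturated subfamily corresponding to the summands of degree at least $-e$. For $e\ge2b$ we have $I\subset Y_e$. Evaluation at a general point of $\mathbf P^1$ embeds $p_*\mathcal X(e)/p_*\mathcal X(e-1)$ in the fibre of $\mathcal Y_e$, with torsion cokernel. Therefore
$$0\le\delta(Y_e)\le\delta(p_*\mathcal X(e))-\delta(p_*\mathcal X(e-1)),$$
and so
$$\sum_{2b\le e<5b}\delta(Y_e)\le5b\Delta.$$

For at least $2b$ of these values of $e$, no summand has degree $-e-1$. Fix such an $e$ with $\delta(Y_e)\le5\Delta/2$, and put $\mathcal Y=\mathcal Y_e$. The module $p_*(\mathcal X/\mathcal Y)(e-1)$ vanishes. The module $R^1p_*(\mathcal X/\mathcal Y)(e-1)$ is high, because $X/Y$ is high. Hence $\Phi(\mathcal Y(e))\le\Phi(\mathcal X(e))$, and we have
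$$\delta(Y)\le\tfrac52\Delta,\qquad\Phi(\mathcal Y(e+2b))\le10b\Delta.\tag{11}$$

We now show that $Y$ is defined over $L_0$, by the argument of Grauert and Mülich [GM]. The derivations of $\kappa(s)/L(s)$ form the generic fibre of a subbundle $\mathcal V\subset\mathrm{Der}_K(\kappa)\otimes\mathcal O_{\mathbf P^1}$. It consists of the deformations of the curve which fix its value at $s$. This bundle is an extension of the kernel of $V^2\otimes\mathcal O\to V\otimes\mathcal O(1)$ by the kernel of $H^0(\mathcal K(2b))\otimes\mathcal O\to\mathcal K(2b)$. It is therefore a sum of copies of $\mathcal O(-1)$.

Differentiation gives a map $\mathcal V\otimes\mathcal Y\to p^*E/\mathcal Y$. This lands in $\mathcal X/\mathcal Y$, since $X$ is defined over $L$. On the generic line its source has summands of degree at least $-e-1$, while $\mathcal X/\mathcal Y$ has summands of degree at most $-e-2$. So the map vanishes, and $Y$ is defined over $L(s)$. The construction is invariant under translations of $s$ and under $\Gamma\times\mathbf G_m$. Hence $Y$ is defined over $L_0$.

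*Step 3: invariant maps have large degree.*

Let $\mathcal R$ be as in Lemma 10, and let $f:P\dashrightarrow\mathcal R$ be a non-constant rational map given by an $L_0$-point. We claim that $f$ has $\Theta$-degree at least $b$ on our curve.

Suppose first that $f$ depends only on $u$. It is defined on a $\Gamma$-stable open subset of $V$ whose complement has codimension at least two. There $f^*\Theta$ is trivial, and its natural linearisation is given by a character of $\Gamma$ defined over $K$. Since $y$ is a single closed point, this character has the form $\det^i\cdot\mathrm{Norm}^{i'}$. The diagonal scalars act trivially on $V$, and hence on $f^*\Theta$, so $ki+Mi'=0$. Thus $i'$ is divisible by the denominator of $M/k$, which is the denominator of $\mu$. The degree of $f$ on a general line in $\mathbf P(V)$ is $M|i'|$. It is positive by Lemma 10, and so is at least $Mn=b$.

Otherwise $\mathcal K$ has rank at least two, and $f$ is non-constant on the general fibre of $\mathbf P(\mathcal K)\to\mathbf P^1$. It is defined outside codimension two, and $f^*\Theta$ extends to a line bundle of degree $i\ge1$ on the fibres. For $e'\ge b$, a general section of $\mathcal K(e')$ gives a curve avoiding the indeterminacy locus. Its degree has the form $ie'+i'$. This is non-negative for $e'=b$, so it is at least $b$ for $e'=2b$.

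*Step 4: the contradiction.*

Apply Proposition 11 to $\mathcal Y(e+2b-1)$, with $v=2b$. We obtain $U\subset Y^j$ and $W=Y^j/U$ over a field $K_1=\kappa'(s)$, which is regular over $L_0$. Put
$$\beta_l=\frac{\operatorname{rk}W_{<\nu_l}}{r_l^2}+\frac{\operatorname{rk}W_{\nu_l}}{n^2}+\frac{\operatorname{ht}(W_{\nu_l})}{b\,r_l}.$$
Since $\operatorname{rk}Y<n$ and $\Delta\ge1/n$, Proposition 11 and (11) give
$$\sum_l\beta_l<(5+1+10)j\Delta=16j\Delta.\tag{12}$$

Inside a large algebraically closed field, choose an $L_0$-isomorphic copy $K_2$ of $K_1$ which is algebraically independent of $K_1$ over $L_0$. Since $Y$ and $Z$ are defined over $L_0$, we obtain a conjugate $U'\subset Y^j$ of $U$ with the same numerical properties. Put
$$W'=Y^j/U',\qquad\bar W=\big(Y^j/(U+U')\big)_{\le\nu}.$$
We have $\hom(U,Z)=\hom(U',Z)\le z\delta(U)$ and $0\le\delta(\bar W)\le j\delta(Y)-\delta(U)$. So
$$j\hom(Y,Z)\le2z\delta(U)+\hom(\bar W,Z)\le2jz\delta(Y)+\operatorname{ex}(\bar W).\tag{13}$$

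We now check the hypothesis of Proposition 8 for $\bar W$. Let $B$ be a reduction of size $i$, and let $R\notin\mathcal S$ be a factor of $B$ of slope $\nu_l$. The cokernel of $W_{\nu_l}^i\to B_{\nu_l}$ has rank at most $i\operatorname{rk}W_{<\nu_l}$, and $\operatorname{rk}R\ge r_l$. Hence
$$\frac{[B:R]}{i\operatorname{rk}R}\le\frac{\operatorname{rk}W_{<\nu_l}}{r_l^2}+\frac{[W:R]}{\operatorname{rk}R}.$$
The same holds with $W'$ in place of $W$. So we may assume that $R$ is a factor of both. Its moduli point is then defined over $\bar K_1\cap\bar K_2=\bar L_0$. Since $K_1/L_0$ is regular, all conjugates of $R$ over $L_0$ occur in $W$ with the same multiplicity. There are two cases.

* Suppose that $R$ is defined over $\bar K$. As $R\notin\mathcal S$, either its rank is at least $n$ or it has at least $M>n^2$ conjugates. Either way, $[W:R]/\operatorname{rk}R\le\operatorname{rk}W_{\nu_l}/n^2$.
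* Otherwise the sum of the distinct conjugates of $R$ defines a non-constant map as in Step 3. By additivity $b\,[W:R]\le\operatorname{ht}(W_{\nu_l})$, so $[W:R]/\operatorname{rk}R\le\operatorname{ht}(W_{\nu_l})/(b\,r_l)$.

Thus $[B:R]\le i\beta_l\operatorname{rk}R$ in every case.

Proposition 8 now gives a reduction $B$ of $\bar W$, of some size $i$, with all its factors in $\mathcal S$. It is a quotient of $Y^{ij}$. By (11), (12) and (13),
$$ij\hom(Y,Z)-\hom(B,Z)<21\,ijz\Delta.\tag{14}$$

Since $I\subset Y\subset X$, Step 1 shows that composition with $\phi$ is a surjection
$$\mathrm{Hom}(Y^{ij},Z)\to\mathrm{Hom}(F^{ij},Z).$$
This surjection kills $\mathrm{Hom}(B,Z)$. Indeed every map $F\to B$ lands in $B_{>\mu}$ by (7), and $\mathrm{Hom}(B_{>\mu},Z)=0$ by (8). So (14) gives $\hom(F,Z)<21z\Delta$, contradicting (10). Proposition 12 is proved, and Theorems 1–4 follow. □

**Remark 14.** The constants 21 and 64 have not been optimised. The case $n=1$, $N=0$ shows that they cannot be lowered beyond Lefschetz's 2 and 3. The argument does not decide whether $\Theta$ itself is globally generated when $n\ge2$ and $d$ is coprime to $n$.
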